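\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{thma}{Main Result}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\Pol}{\mathcal P}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
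\newcommand{\hh}{\mathfrak h}
\newcommand{\uu}{\mathfrak u}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Saturated fusion systems on groups of order $p^n$ for large primes $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$ and every prime $p>\max\{13n,n^3/6\}$, we determine all saturated fusion systems $\F$ with $O_p(\F)=1$ on groups of order $p^n$. We show that $O^{p'}(\F)$ is a direct product of fusion systems of simple groups of Lie type in characteristic $p$ and of polynomial fusion systems of the kind constructed by Clelland and Parker. For $n=6$ this proves a conjecture of Parker and Semeraro for all $p\ge 79$. No computer calculations are used.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to list the saturated fusion systems $\F$ with $O_p(\F)=1$ on groups of order $p^n$, for arbitrary $n$, once $p$ is large in terms of $n$. Parker and Semeraro \cite{PS} produced such lists by computer, assuming also that $O^p(\F)=\F$, for the nine orders $3^4,\dots,3^7$, $5^4,5^5,5^6$, $7^4,7^5$. Their tables contain many examples that are special to the prime in question. We show that for large primes only two families remain.

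The first family comes from the groups of Lie type in characteristic $p$. To describe the second, let $q$ be a power of $p$ and $2\le \ell\le p-1$. Let $V$ be the $\FF_q\SL_2(q)$-module of homogeneous polynomials of degree $\ell$ in two variables, and let $U$ be a Sylow $p$-subgroup of $\SL_2(q)$. Put
$$S_\ell(q)=V\rtimes U,\qquad R=UZ(S_\ell(q)),\qquad Q=UZ_2(S_\ell(q)).$$
These groups have orders $q^{\ell+2}$, $q^2$ and $q^3$. Clelland and Parker \cite{CP} constructed two saturated fusion systems on $S_\ell(q)$ with no non-trivial normal $p$-subgroup. The classes of essential subgroups are represented by $V$ and $R$ in the first, and by $V$ and $Q$ in the second. For each of these subgroups, $O^{p'}$ of the outer automizer is $\SL_2(q)$ or $\PSL_2(q)$. Pruning $V$ from the first system \cite[Lemma 6.4]{PS} gives a third system with trivial $O_p$; see \cite[Section 4]{GPSvB}. We apply $O^{p'}$ to these three systems and denote the results by
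$$\Pol_\ell(q;V,R),\qquad \Pol_\ell(q;V,Q),\qquad \Pol_\ell(q;R).$$

\begin{thma}
Suppose that $n\ge1$ and that $p>\max\{13n,n^3/6\}$ is a prime. Let $\F$ be a saturated fusion system on a group $S$ of order $p^n$ with $O_p(\F)=1$. Then $O^{p'}(\F)\cong \F_1\times\dots\times\F_t$, where each $\F_j$ is one of the following:
\begin{enumerate}
\item the $p$-fusion system of a finite simple group of Lie type in characteristic $p$ of (twisted) Lie rank at least $2$;
\item $\Pol_\ell(q;R)$ or $\Pol_\ell(q;V,R)$ with $\ell\ge2$, or $\Pol_\ell(q;V,Q)$ with $\ell\ge3$.
\end{enumerate}
The factors are unique up to order, and every such product on a group of order $p^n$ occurs. Moreover, $S$ has exponent $p$ and $O^p(\F)=\F$.
\end{thma}

The systems $\F$ with a given $O^{p'}(\F)$ are listed in Theorem~\ref{t:all}, so the classification is complete in this range. It applies to all but finitely many primes for each $n$. It does not reprove the nine computed cases, which lie below the bound.

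For $p$ odd, complete results were known when $n\le5$ \cite{RV,MM,Gr3,PS}, and for the orders $3^6$, $3^7$ and $5^6$ \cite{PS}. For $p=2$ the reduced systems are known up to order $2^{10}$ \cite{AOV17,BGLvB}. Other classifications prescribe the structure of $S$. They treat groups with an abelian or extraspecial maximal subgroup \cite{Ol,COS,MM}, groups of maximal class \cite{GP}, Sylow subgroups of rank $2$ groups of Lie type \cite{vB}, and the groups $S_\ell(q)$ \cite{GPSvB}. Onofrei \cite{On} relates fusion systems that are assumed to have a parabolic family to groups of Lie type. We know of no earlier classification, for any fixed $n\ge6$, that covers all groups of order $p^n$ for infinitely many primes.

In Section~\ref{s:back} we pass from $S$ to its Lie ring and attach a rank one Lie algebra to each essential subgroup. Section~\ref{s:nonnormal} deals with essential subgroups that are not normal in $S$. A trace identity shows that such a subgroup has just one non-central chief factor. This is a large prime counterpart of pushing up theorems such as that of Niles \cite{Ni}. We then climb the normalizer tower, an idea taken from Grazian's work on pearls \cite{Gr} (compare also \cite[Lemma 4.11]{PS}). In Section~\ref{s:torus} we show that the tori of the essential subgroups commute, and so grade $S$ by weights. In Section~\ref{s:class} the non-normal essential subgroups split off polynomial factors, and the weights that remain form a positive root system. Section~\ref{s:small} tabulates the outcome for $n\le 8$ and deduces \cite[Conjecture 1]{PS} for $p\ge79$.

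\section{Background}\label{s:back}

From now on $p>\max\{13n,n^3/6\}$ and $\F$ is a saturated fusion system on a group $S$ of order $p^n$. If $S\ne1$ and $O_p(\F)=1$ then $S$ is non-abelian, so we assume $n\ge3$. Our terminology follows \cite{AKO}, and maps act on the left.

\subsection{Fusion systems}
For an essential subgroup $E$, set
$$A_E=O^{p'}(\Aut_\F(E)),\qquad H_E=A_E/\Inn(E).$$
Let $O^{p'}_*(\F)$ be the subsystem generated by the groups $O^{p'}(\Aut_\F(P))$ for $P\le S$. Let $\Aut^0_\F(S)$ be generated by those $\alpha\in\Aut_\F(S)$ whose restriction to some $\F$-centric subgroup lies in $O^{p'}_*(\F)$. We collect some standard facts.

\begin{Lem}\label{l:std}
\begin{enumerate}
\item Let $\E$ be a set of essential subgroups which meets every $\F$-class of essential subgroups. Then $\F=\langle\Aut_\F(S),A_E\mid E\in\E\rangle$. Hence a subgroup of $\bigcap_{E\in\E}E$ which is invariant under these groups is normal in $\F$.
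\item If $P$ is $\F$-centric and fully normalized, then each $p'$-subgroup of $\Aut_\F(P)$ normalizing $\Aut_S(P)$ lifts isomorphically to $\Aut_\F(N_S(P))$.
\item $O^{p'}(\F)=\langle O^{p'}_*(\F),\Aut^0_\F(S)\rangle$, and $O^{p'}$ commutes with direct products.
\item The essential subgroups of a product $\F_1\times\F_2$ on $S_1\times S_2$ are the groups $E_1\times S_2$ and $S_1\times E_2$ with $E_j$ essential in $\F_j$.
\end{enumerate}
\end{Lem}

\begin{proof}
By the Frattini argument, $\Aut_\F(E)$ is generated by $A_E$ and automorphisms that extend to $N_S(E)$. Also, $\F$-conjugate essential subgroups are conjugate by a morphism between their normalizers. So (1) follows from the Alperin--Goldschmidt theorem by downward induction on order. In (2) the automorphisms extend by saturation, and the kernel of restriction is a $p$-group, so the Schur--Zassenhaus theorem applies. For (3) see \cite[Theorem I.7.7]{AKO}; the statement on products follows from the description of $\Aut^0_\F(S)$. Part (4) holds because centric radical subgroups of a product are products \cite[Section 3]{AOV12}.
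\end{proof}

\subsection{Lie rings}
Since $S$ has class less than $p$, the Lazard correspondence \cite[Chapter 10]{Kh} makes $S$ a nilpotent Lie ring, which we write additively. Subgroups are subrings and normal subgroups are ideals. Homomorphisms, normalizers and centralizers are the same for the two structures. Conjugation by $y$ is $\exp(\ad y)$, and $\Phi(P)=[P,P]+pP$. Since $p>2n$, for each $M\le S$ the logarithm identifies a $p$-subgroup of $\Aut(M)$ with a Lie ring of derivations of $M$.

Fix a finite field $k$ containing $\FF_{p^s}$ for all $s\le 2n$. Let $\mathcal O$ be the unramified extension of $\ZZ_p$ with residue field $k$. For a section $M$ of $S$ put $\wt M=M\otimes\mathcal O$. The Frobenius automorphism $\Fr$ of $\mathcal O$ acts on $\wt M$, and the $\Fr$-invariant submodules are exactly the $\wt{M}_1$ with $M_1$ an additive subgroup of $M$. Inside $\wt M$, angle brackets denote $\mathcal O$-spans, and a \emph{line} is a submodule of length one.

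\subsection{Automizers of essential subgroups}
The classification of the finite simple groups enters our argument only through the next result. It holds under much weaker bounds on $p$ than ours.

\begin{Thm}[{\cite[Theorems A and B]{Gu}}]\label{t:gur}
Let $G$ be a finite group with $O_p(G)=1$, and let $M$ be a faithful $G$-module of dimension at most $n$ in characteristic $p$. Then $M$ is semisimple, and $O^{p'}(G)$ is a (possibly empty) central product of quasisimple groups of Lie type in characteristic $p$.
\end{Thm}

Let $E$ be essential and $N=N_S(E)$. The group $H_E$ acts faithfully on $E/\Phi(E)$ and has a strongly $p$-embedded subgroup. So it has a single quasisimple factor, of rank one. Thus $H_E$ is a central quotient of $\SL_2(q)$ or $\SU_3(q)$ for some $q=p^r$.

Let $T_E$ be a complement to $\Aut_S(E)$ in $N_{A_E}(\Aut_S(E))$. Put $s=r$ in the first case and $s=2r$ in the second. Then $T_E=\{t_E(\xi)\mid\xi\in\FF_{p^s}^\times\}$, where $t_E(\xi)$ corresponds to $\mathrm{diag}(\xi,\xi^{-1})$ or $\mathrm{diag}(\xi,\xi^{q-1},\xi^{-q})$ respectively. Set $I_E=\ZZ/s\ZZ$ and let $(\eps_i)$ be the standard basis of $\ZZ^{I_E}$. An eigenvector of $T_E$ has \emph{weight} $\sum a_i\eps_i$ if $t_E(\xi)$ acts on it as the Teichm\"uller lift of $\prod\xi^{a_ip^i}$. Two integer vectors that define the same character, and whose coordinates differ by less than $p-1$, are equal. All weights below have coordinates of absolute value at most $n$. Since $3n<p-1$, they are well defined and add under brackets. The map $\Fr$ permutes the coordinates cyclically.

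Let $\hh$ be the Lie algebra over $k$ of the Weil restriction of $\SL_2$ or $\SU_3$ from $\FF_q$ to $\FF_p$. It is the direct sum of $r$ copies of $\mathfrak{sl}_2$ or $\mathfrak{sl}_3$, with Chevalley generators $e_i,h_i,f_i$ for $i\in I_E$. Let $\uu$ and $\uu^-$ be generated by the $e_i$ and the $f_i$ respectively. Then $\wt{N/E}=\uu$. The weight of $e_i$ is $2\eps_i$ in the linear case and $2\eps_i-\eps_{i+r}$ in the unitary case. In particular, every weight of $\uu$ has positive coordinate sum.

An \emph{$H_E$-section} is an $A_E$-invariant section of $E$ of exponent $p$ which is centralized by $E$.

\begin{Lem}\label{l:mod}
Let $M$ be an $H_E$-section. Then $\wt M$ is a semisimple $\hh$-module with the same submodules as for $H_E$. For $y\in N$, the map $\ad y$ acts as the image of $y$ in $\uu$. On a vector of weight $\sum a_i\eps_i$, the element $h_i$ acts as $a_i$. For each root subalgebra $\mathfrak{sl}_2$, the module $\wt M$ is a direct sum of the usual modules $L(a)$ of dimension $a+1\le n$.
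\end{Lem}

\begin{proof}
Semisimplicity follows from Theorem~\ref{t:gur}. By Steinberg's theorems, each irreducible summand extends to the product of $r$ copies of $\SL_2$ or $\SL_3$, with a restricted highest weight $\mu$. Applying powers of $f_i$ to a highest weight vector shows that $\mu(h_i)<n$. So every weight takes values of absolute value less than $2n<p$ on the coroots. Therefore each root subgroup $\SL_2$ acts as a direct sum of irreducible Weyl modules, and root elements act as exponentials of root vectors. The assertions follow.
\end{proof}

We shall also use an element $w_E\in N_{A_E}(T_E)$ representing the Weyl reflection of $H_E$. It exists by coprime action, and in the linear case it inverts $T_E$.

\section{Essential subgroups which are not normal}\label{s:nonnormal}

\begin{Prop}\label{p:trace}
Suppose that $E$ is essential and not normal in $S$. Then $H_E\cong\SL_2(q)$. The non-zero $T_E$-weights of $\wt E$ are the $\pm\eps_i$, and their weight spaces are lines.
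\end{Prop}

\begin{proof}
Put $N=N_S(E)$ and choose $u\in N_S(N)\setminus N$. Define $\varphi:E\to N/E$ by $\varphi(y)=[u,y]+E$. Then $\varphi\neq0$. Since $N/E$ has exponent $p$, the Jacobi identity shows that $\varphi$ vanishes on $\Phi(E)$ and that
\begin{equation}\label{e:equiv}
\varphi([e,y])=[e,\varphi(y)]\qquad(e\in N,\ y\in E).
\end{equation}
We extend $\varphi$ to a $k$-linear map $\wt{E/\Phi(E)}\to\uu$. Let $\kappa$ be the trace form of $\hh$ on the direct sum of the $A_E$-composition factors of $E$, tensored with $k$. We claim that, for $y\in\wt{E/\Phi(E)}$ and $f\in\uu^-$,
\begin{equation}\label{e:trace}
\kappa(\varphi(y),f)=\tr_{\uu}\bigl(e\mapsto\varphi([f,e]\,y)\bigr).
\end{equation}

By linearity we may assume that $y\in E$ and that $f$ is induced by a derivation $w_E(\ad e)w_E^{-1}$ of $E$ with $e\in N$. We call this derivation $f$ as well. Form the $\FF_p$-spaces
$$N^*=\bigoplus_m\Omega_m(N)/\Omega_{m-1}(N)\ \supseteq\ E^*=\bigoplus_m\Omega_m(E)/\Omega_{m-1}(E).$$
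The Lie ring $N_S(N)$ acts on $N^*$ by strictly triangular matrices, and $f$ acts on $E^*$. Choose elements $b_j\in\Omega_{m_j}(N)$ whose images form a basis of $N/E$ adapted to the filtration by the images of the $\Omega_m(N)$. Their classes $b_j^*$, taken in degree $m_j$, span a complement to $E^*$. Extend $f$ to a linear map $f^*$ on $N^*$ by putting $f^*b_j^*=0$, and set
$$\theta=[f^*,\ad y]-\ad(fy).$$
As $f$ is a derivation, $\theta$ vanishes on $E^*$. It maps $b_j^*$ to the class of
$$f[y,b_j]-[fy,b_j]=[\ad b_j,f]\,y\in\Omega_{m_j}(E).$$
Hence $\tr(\ad u\circ\theta)$ is the sum over $j$ of the coefficient of $b_j$ in $\varphi([\ad b_j,f]y)$. This is the negative of the right side of \eqref{e:trace}. On the other hand, $\tr(\ad u\circ\ad(fy))=0$ by triangularity, and so
$$\tr(\ad u\circ\theta)=\tr([\ad y,\ad u]f^*)=-\tr(\ad[u,y]\circ f^*).$$
Since $f^*$ maps $N^*$ into $E^*$, the last trace can be computed on $E^*$, where it equals $\kappa(\varphi(y),f)$. This proves \eqref{e:trace}.

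Let $\beta$ be a positive root of $\hh$, with triple $e_\beta,h_\beta,f_\beta$, and let $\varphi_\beta$ be the $e_\beta$-coordinate of $\varphi$. Decompose the sum of the composition factors of $\wt E$ into modules $L(a)$ for this triple, and let $b$ be the largest $a$ that occurs. As $\Fr$ is transitive on the simple factors of $\hh$, we have $b\ge1$. Now $\kappa(e_\beta,f_\beta)$ is the residue of the integer
$$K=\sum a(a+1)(a+2)/6\ \ge\ b.$$
We have $|E|=p^m$ with $m\le n-2$, and therefore
\begin{equation}\label{e:bound}
K+b+1\le (m^3-m)/6+m\le n^3/6<p.
\end{equation}
Suppose that $\varphi_\beta\ne0$ and that
\begin{equation}\label{e:eig}
K\varphi_\beta(y)=-\varphi_\beta(h_\beta y)\quad\text{for all }y.
\end{equation}
Taking a weight vector $y$ with $\varphi_\beta(y)\neq0$ gives $K\equiv a\pmod p$ for some $a$ with $|a|\le b$. By \eqref{e:bound}, $K=a=b$, and this forces $K=b=1$. Thus $h_\beta$ has the eigenvalues $1$ and $-1$ once each on the composition factors of $\wt E$, and its other eigenvalues are $0$.

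In the linear case, \eqref{e:trace} with $f=f_\beta$ is precisely \eqref{e:eig}. So the last conclusion holds for some $h_i$, and hence for every $h_i$ by applying $\Fr$. The irreducible $\hh$-modules in question are tensor products of modules for the simple factors, so the proposition follows.

It remains to exclude the unitary case. Put $i'=i+r$ and $e_\gamma=[e_i,e_{i'}]$. Then $[f_i,e_\gamma]=e_{i'}$, and $\varphi_\gamma(e_{i'}y)=-\varphi_i(y)$ by \eqref{e:equiv}. So \eqref{e:trace} with $f=f_i$ reads
$$(K+1)\varphi_i(y)=-\varphi_i(h_iy).$$
For $|a|\le b$ we have $0<K+1-a<p$. Hence $\varphi_i=0$ for all $i\in I_E$. Thus $\varphi_\gamma\ne0$ for some non-simple root $\gamma$, and \eqref{e:trace} with $f=f_\gamma$ gives \eqref{e:eig} for $\gamma$. Consequently exactly one weight $\mu$ of $\wt E$ takes the value $1$ on $h_\gamma=h_i+h_{i'}$. But $\Fr^r$ interchanges $i$ and $i'$, so it fixes $\mu$. Then $\mu(h_\gamma)=2\mu(h_i)$ is even, a contradiction.
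\end{proof}

\begin{Def}\label{d:chain}
Let $E$ be essential and not normal in $S$, and let $N_S(E)\le M\le S$. A \emph{chain decomposition} of $M$ of length $d\ge 2$ consists of a lift of $T_E$ to $\Aut_\F(M)$ together with a decomposition
$$\wt M=\wt C\oplus\bigoplus_{i\in I_E}\langle x_i,v_{i,1},\dots,v_{i,d}\rangle,\qquad C=C_M(T_E),$$
with the following properties.
\begin{enumerate}
\item The vectors $x_i$ and $v_{i,j}$ span lines of weights $-\eps_i$ and $j\eps_i$.
\item $\wt E=\wt C+\langle x_i,v_{i,1}\mid i\in I_E\rangle$.
\item $[x_i,v_{i,j}]=v_{i,j-1}$ for $j\ge2$, and $z_i:=[x_i,v_{i,1}]$ lies in $\wt C$.
\item All other brackets between the vectors in (1) vanish, and these vectors commute with $\wt C$.
\end{enumerate}
\end{Def}

The $z_i$ are central in $\wt M$. Applying $\Fr$ shows that they are all zero or all non-zero.

\begin{Prop}\label{p:tower}
Each non-normal essential subgroup is $\F$-conjugate to an essential subgroup $E$ for which $S$ has a chain decomposition of length $d\ge3$.
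\end{Prop}

\begin{proof}
Lift $T_E$ to $N=N_S(E)$ by Lemma~\ref{l:std}(2). By Proposition~\ref{p:trace}, the non-zero weights of $\wt N$ are $-\eps_i$, $\eps_i$ and $2\eps_i$, and each weight space is a line. By Lemma~\ref{l:mod}, the bracket of the lines of weights $-\eps_i$ and $2\eps_i$ is non-zero. The ring $\wt C$ acts nilpotently, and so trivially, on each line. The remaining brackets are determined by weights. Hence $N$ has a chain decomposition of length $2$.

Suppose that $M<S$ has a chain decomposition of length $d$. Transporting everything by an $\F$-morphism defined on $M$, we may assume that $M$ is fully normalized. As $N_S(E)\le M$, the subgroup $E$ remains essential. It suffices to show that $N_S(M)$ has a chain decomposition of length $d+1$. Put $G=\Aut_\F(M)$, and define
$$\wt B=\wt C+\langle v_{i,1}\mid i\in I_E\rangle,\qquad M_i=\langle x_i,v_{i,1},\dots,v_{i,d},z_i\rangle.$$

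\emph{Step 1: every derivation $\delta$ of $M$ satisfies $\delta \wt B\subseteq \wt B$ and $\delta M_i\subseteq M_i+\wt B$.}
The ring $\wt M/\wt C$ is the direct sum of the images of the ideals $M_i$, and the centre of the $i$th summand is spanned by $v_{i,1}$. Let $m\in M_i$, and let $a$ lie in $\wt C$ or in $M_j$ with $j\neq i$. Then
$$[\delta a,m]=-[a,\delta m]\in M_i\cap\Bigl(\wt C+\sum_{j\ne i}M_j\Bigr)\subseteq\wt C.$$
So the $i$th component of $\delta a$ lies in $\langle v_{i,1}\rangle$. This gives $\delta\wt C\subseteq\wt B$ and $\delta M_j\subseteq M_j+\wt B$. Finally, $v_{i,1}=(\ad x_i)^{d-1}v_{i,d}$. Hence $\delta v_{i,1}$ lies in the $d$th term $\langle v_{i,1},z_i\rangle$ of the lower central series of $M_i$, which is contained in $\wt B$.

Set $P=M/(B+[M,M])$, so that $\wt P=\bigoplus_i\langle x_i,v_{i,d}\rangle$. We make $P$ a $2$-dimensional $\FF_q$-space by letting $\xi$ act on the $i$th summand as $\xi^{p^i}$. The image $L$ of $E$ is a $1$-dimensional subspace, and $t_E(\xi)$ acts as $\mathrm{diag}(\xi^{-1},\xi^d)$. By Step 1, applied to logarithms, the $p$-elements of $G$ act $\FF_q$-linearly on $P$. So $O^{p'}(G)$ induces a subgroup $X$ of $\SL_2(q)$.

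\emph{Step 2: a $p$-element $\alpha\in G$ which stabilizes $L$ is inner.}
The derivation $\delta=\log\alpha$ annihilates $L$. So, by Step 1, $\delta x_i\in\wt B+\langle v_{i,j}\mid 2\le j<d\rangle$. There is a unique $m\in\langle v_{i,j}\mid i\in I_E,\ j\ge3\rangle$ with $(\delta-\ad m)x_i\in\wt B$ for all $i$. By uniqueness $m$ is fixed by $\Fr$, so $m\in M$. Now $\alpha'=\exp(\delta-\ad m)$ lies in $\alpha\Inn(M)$ and normalizes $E$. By Sylow's theorem there is $\beta\in G$ such that $\beta\alpha'\beta^{-1}$ is conjugation by some $g\in N_S(M)$. Both $g$ and $\beta(N_S(E))\le M$ normalize $\beta(E)$. Since $E$ is fully normalized, $g\in M$. Thus $\alpha$ is inner.

\emph{Step 3: $\Aut_S(M)$ is normal in $G$.}
Since $M$ is centric and $M<S$, we have $\Aut_S(M)>\Inn(M)$. So Step 2 shows that $X\ne1$ and that no non-trivial $p$-element of $X$ stabilizes $L$. By Dickson's theorem \cite[II.8.27]{Hu}, $X$ is a $p$-group or is conjugate in $\mathrm{GL}_2(q)$ to $\SL_2(q_0)$ for a subfield $\FF_{q_0}$.

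Suppose the latter. Then $q_0<q$, because $\SL_2(q)$ has non-trivial $p$-elements stabilizing $L$. The normalizer of $X$ has image $\PGL_2(q_0)$ in $\PGL_2(q)$, and the elements of this image have order at most $\sqrt q+1$. However, $T_E$ normalizes $X$, and its image is cyclic of order at least $(q-1)/(d+1)>\sqrt q+1$. This is a contradiction.

Hence $X$ is a $p$-group. By Step 2, $O^{p'}(G)/\Inn(M)$ is an extension of a $p'$-group by $X$, and so $G$ is $p$-soluble. Apply Theorem~\ref{t:gur} to $G/O_p(G)$ acting on the sum of the composition factors of $M$. It gives $O^{p'}(G)=O_p(G)=\Aut_S(M)$. We also obtain $N_S(M)/M\cong X$.

\emph{Step 4: the next term.}
The unique $1$-space fixed by $X$ is $T_E$-invariant and is not $L$, so it is the other eigenspace of $T_E$. On the root subgroup containing $X$, the group $T_E$ has the weights $(d+1)\eps_i$. These are distinct and are permuted transitively by $\Fr$. So this root subgroup is an irreducible $\FF_pT_E$-module, and it equals $X$.

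By Step 3 and Lemma~\ref{l:std}(2), $T_E$ lifts to $N_S(M)$. The new weight spaces are lines $\langle v_{i,d+1}\rangle$ of weight $(d+1)\eps_i$. Their action on $\wt P$ shows that $[x_i,v_{i,d+1}]\ne0$, and we scale so that this bracket is $v_{i,d}$. These lines commute with $\wt C$ by nilpotence, and all other new brackets vanish by weights. This completes the induction. Since $N_S(E)<S$, the final length is at least $3$.
\end{proof}

\section{The torus and its weights}\label{s:torus}

Fix a complement $\Gamma$ to $\Inn(S)$ in $\Aut_\F(S)$. Let $\E$ be the set of essential subgroups $E$ such that
\begin{itemize}
\item $\{\gamma\in N_\Gamma(E)\mid\gamma|_E\in A_E\}$ restricts isomorphically onto a complement $T_E$ to $\Aut_S(E)$ in $N_{A_E}(\Aut_S(E))$; and
\item if $E$ is not normal, then $S$ has a chain decomposition with respect to this lift of $T_E$.
\end{itemize}
We regard $T_E$ as a subgroup of $\Gamma$. The set $\E$ is $\Gamma$-invariant. Every $p'$-subgroup of $\Aut_\F(S)$ is $\Inn(S)$-conjugate into $\Gamma$. So, by Lemma~\ref{l:std}(2) and Proposition~\ref{p:tower}, $\E$ meets every $\F$-class of essential subgroups. For $E\in\E$, the $T_E$-weights of $\wt S$ have coordinates of absolute value at most $n-1$. Put $T=\langle T_E\mid E\in\E\rangle$, a normal subgroup of $\Gamma$.

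\begin{Lem}\label{l:low}
Let $D\in\E$ be normal in $S$. Every $T_D$-weight of $D/([S,D]+pD)$ has all its coordinates non-positive. If $Y$ is a $T_D$-invariant ideal of $S$ with $D\not\le Y$, then some $T_D$-weight of $S/Y$ has this property.
\end{Lem}

\begin{proof}
The weights in the first statement are lowest weights of the semisimple $\hh$-module $\wt{D/\Phi(D)}$. For the second, $D/((D\cap Y)+[S,D]+pD)$ is non-zero by nilpotence, and it is isomorphic to a section of $S/Y$.
\end{proof}

\begin{Prop}\label{p:comm}
The group $T$ is abelian and normalizes every member of $\E$.
\end{Prop}

\begin{proof}
The $p'$-group $\Gamma$ acts faithfully on $S/\Phi(S)$. Lift this representation to a faithful unitary one. For $E\in\E$, choose $\xi\in\FF_{p^s}^\times$ whose Brauer lift is $\exp(2\pi\sqrt{-1}/(p^s-1))$. Then $t_E(\xi)$ generates $T_E$. Its eigenvalues have arguments of absolute value at most
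$$2\pi\frac{(n-1)(1+p+\dots+p^{s-1})}{p^s-1}=\frac{2\pi(n-1)}{p-1}<\frac12 .$$

We now recall Frobenius's argument from the proof of Jordan's theorem. Let $a$ and $b$ lie in a finite unitary group, both within distance $\frac12$ of $1$ in the operator norm. Put $b_0=b$ and $b_{j+1}=ab_ja^{-1}b_j^{-1}$. Then $\|b_{j+1}-1\|\le2\|a-1\|\,\|b_j-1\|$, so $b_j=1$ for large $j$. If $a$ commutes with $b_{j+1}$, then it commutes with $a'=b_jab_j^{-1}$. If $a'\ne a$, some common eigenvector $v$ has different eigenvalues for $a$ and $a'$. Then $b_j^{-1}v$ is orthogonal to $v$, contrary to $\|b_j-1\|<\frac12$. So $a$ commutes with $b_j$, and by downward induction with $b$. Hence $T$ is abelian.

Let $t\in T$ and $E\in\E$. If $E$ is not normal, it is a sum of $T_E$-weight spaces, and so $t(E)=E$. If $E$ is normal, then $S/t(E)$ has the same $T_E$-weights as $S/E$. These have positive coordinate sum, so $E\le t(E)$ by Lemma~\ref{l:low}.
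\end{proof}

Let $I$ be the disjoint union of the sets $I_E$ for $E\in\E$. We obtain a Lie ring grading
$$\wt S=\bigoplus_{\lambda\in\ZZ^I}\wt S_\lambda$$
by the eigenspaces of $T$. From now on, \emph{weight} refers to this grading unless a particular $T_E$ is named. We write $\lambda(h_i)$ for the $i$th coordinate of $\lambda$. Both $\Fr$ and $\Gamma$ permute the weight spaces by permuting $I$.

For $i\in I_E$, the root vectors of $\uu$ have distinct $T_E$-weights. So $e_i$ is an eigenvector for $T$, of weight $\alpha_i$ say. We lift it to a vector of $\wt{N_S(E)}$ of the same weight, again called $e_i$.

\begin{Lem}\label{l:lef}
Let $E\in\E$ and $i\in I_E$.
\begin{enumerate}
\item If $\lambda(h_i)=-m\le0$, then $(\ad e_i)^m:\wt E_\lambda\to\wt E_{\lambda+m\alpha_i}$ is bijective. In particular, $\ad e_i$ is injective on $\wt E_\lambda$ if $\lambda(h_i)<0$, and $\wt E_\lambda\subseteq[e_i,\wt E]$ if $\lambda(h_i)>0$.
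\item Let $M$ be $E$ or a $T$-invariant $H_E$-section. An endomorphism of $\wt M$ which commutes with $\ad e_i$ and lowers the $i$th coordinate of weights by $2$ is zero.
\item On a $T$-invariant $H_E$-section, $f_i$ has degree $-\alpha_i$.
\end{enumerate}
\end{Lem}

\begin{proof}
By Lemma~\ref{l:mod}, (1) holds on every $T$-invariant $H_E$-section. In particular it holds on the factors of the lower exponent-$p$ central series of $E$, and hence on $E$.

Let $g$ be as in (2) and write $e=\ad e_i$. By (1), $\wt M$ is spanned by vectors $e^jv$, where $v$ has $i$th coordinate $-m\le0$ and $e^{m+1}v=0$. Then $gv$ has $i$th coordinate $-m-2$ and is killed by $e^{m+1}$. So $gv=0$ by (1).

For (3), let $t\in T$ act on $e_i$ by the scalar $c$. Then $[e_i,c\,tf_it^{-1}]=h_i=[e_i,f_i]$, and so $c\,tf_it^{-1}=f_i$ by (2).
\end{proof}

The next lemma is our source of normal subgroups of $\F$.

\begin{Lem}\label{l:inv}
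Let $E\in\E$, and let $J$ be the ideal of $N_S(E)$ generated by an additive subgroup $Y$ of $E$. Then $J$ is $A_E$-invariant in each of the following cases:
\begin{enumerate}
\item $T_E$ centralizes $J$;
\item $\wt Y=\bigoplus_{\lambda\in \Lambda}\wt E_\lambda$, where $\Lambda\subseteq\ZZ^I$ satisfies $\Lambda-\alpha_i\subseteq \Lambda$ for all $i\in I_E$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $J_1$ be the smallest $A_E$-invariant ideal of $E$ containing $Y$, so that $J\le J_1$. The $H_E$-section $M=J_1/([E,J_1]+pJ_1)$ is generated as a module by the image of $Y$. By nilpotence it suffices to show that $J$ maps onto $M$. For this it is enough that the image of $\wt J$, which is $\uu$-invariant, contains an $\hh$-submodule containing the image of $\wt Y$.

In case (1) the image of $\wt J$ has $T_E$-weight zero, so it is killed by $\uu$. As $\wt M$ is semisimple, it is then killed by $\hh$.

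In case (2), $M$ is $T$-invariant and the image of $\wt Y$ is $\bigoplus_{\lambda\in \Lambda}\wt M_\lambda$. This is invariant under the $h_i$ and, by Lemma~\ref{l:lef}(3), under the $f_i$. By the Poincar\'e--Birkhoff--Witt theorem, the $\uu$-submodule it generates is an $\hh$-submodule.
\end{proof}

\section{Determining the saturated fusion systems}\label{s:class}

Throughout this section we assume that $O_p(\F)=1$.

\subsection{Polynomial factors}
Let $E\in\E$ be non-normal, and use the notation of Definition~\ref{d:chain} with $M=S$. Define subgroups $Z_E$, $S_E$ and $D_E$ by
$$\wt Z_E=\langle z_i\rangle,\qquad \wt S_E=\langle x_i,v_{i,j},z_i\rangle,\qquad \wt D_E=\wt C+\langle v_{i,j}\rangle,$$
where $i$ and $j$ take all their values. Put $\ell=d-1$ if $Z_E=0$, and $\ell=d$ otherwise. The \emph{$i$th chain} is the sequence of the $\ell+1$ non-zero vectors $(\ad x_i)^jv_{i,d}$, $0\le j\le\ell$.

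\begin{Lem}\label{l:tri}
For $D\in\E\setminus\{E\}$, one of the following holds.
\begin{enumerate}
\item $S_E\le D$ and $T_D$ centralizes $S_E$.
\item $D=D_E$ and $H_D$ is a quotient of $\SL_2(q)$. We may identify $I_D$ with $I_E$ so that $x_i$ has $T_D$-weight $2\eps_i$ and the $i$th chain has $T_D$-weights $-\ell\eps_i,(2-\ell)\eps_i,\dots,\ell\eps_i$. Moreover, $C=Z_E\times C_C(T_D)$.
\end{enumerate}
\end{Lem}

\begin{proof}
The lines $\langle x_i\rangle$ and $\langle v_{i,j}\rangle$ are weight spaces of $T$, and all other weight spaces lie in $\wt C$. The $T_E$-weights of $S/\Phi(S)$ are among $0$, $-\eps_i$ and $d\eps_i$.

Suppose first that $D$ is normal in $S$. The $\alpha_j$ with $j\in I_D$ are weights of $S/\Phi(S)$ and are permuted transitively by $\Fr$. So there are three cases.

\emph{Case 1: the $e_j$ lie in $\wt C$.} Then $T_E$ centralizes $S/D$, so $S_E\le D$. Each $\ad e_j$ kills the $x_i$ and $v_{i,m}$, and has image in $\wt C$. By Lemma~\ref{l:lef}(1) these vectors have $T_D$-weight zero. Hence (1) holds.

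\emph{Case 2: the $e_j$ are the $x_i$.} The $x_i$ commute and generate $\wt{S/D}$. So $|S/D|=q$, $H_D$ is a quotient of $\SL_2(q)$, and $D=D_E$. We identify $I_D$ with $I_E$ accordingly, and apply Lemma~\ref{l:lef}(1) to $D$, noting that $(\ad x_i)^{\ell+1}=0$.

Since $v_{i,d}\notin[x_i,\wt D]$, the $i$th coordinate of its $T_D$-weight is $-m$ for some $m\ge0$. Injectivity of $(\ad x_i)^m$ gives $m\le\ell$. The last vector of the $i$th chain has $i$th coordinate $2\ell-m$, so it lies in the image of $(\ad x_i)^{2\ell-m}$. Therefore $2\ell-m\le\ell$, and $m=\ell$. For $i'\ne i$, the vector $v_{i,d}$ is killed by $\ad x_{i'}$ and is not in its image, so its $i'$th coordinate is $0$. This gives the stated weights.

Finally, consider a weight space in $\wt C$ whose $T_D$-weight has non-zero $i$th coordinate. It is killed by $\ad x_i$, so that coordinate is positive. Hence it lies in $[x_i,\wt D]\cap\wt C=\langle z_i\rangle$. Thus (2) holds.

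\emph{Case 3: the $e_j$ are the $v_{i,d}$.} As in Case 2, $H_D$ is a quotient of $\SL_2(q)$ and $\wt D$ is the sum of the other weight spaces. On $\wt D$, the map $\ad v_{i,d}$ sends $x_i$ to $-v_{i,d-1}$ and kills the other weight spaces. So $x_i$ and $v_{i,d-1}$ have $T_D$-weights $-\eps_i$ and $\eps_i$, and the rest of $\wt D$ has $T_D$-weight zero. Then $[x_i,v_{i,d-2}]$ has $T_D$-weight $-\eps_i$, and so it vanishes. This forces $d=3$ and $Z_E=0$. Now $w_D$ maps $\wt E$ onto $\wt C+\langle v_{i,1},v_{i,2}\mid i\in I_E\rangle$, which is an ideal of $\wt S$. This is impossible, since $E$ is fully normalized and not normal.

Suppose now that $D$ is not normal, and use primes for its chain decomposition. The vectors $x'_j$ and $v'_{j,d'}$ span weight spaces outside $\wt{\Phi(S)}$, and they do not commute. So either both lie in $\wt C$, or they span the lines of $x_i$ and $v_{i,d}$ for some $i$, in some order. By applying $\Fr$ we see that the same alternative holds for every $j$. The second alternative is symmetric in $D$ and $E$, and hence so is the first. In the first case, therefore, $S_E\le C_S(T_D)\le D$ and (1) holds.

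In the second case, $(\ad v_{i,d})^2=0\ne(\ad x'_j)^2$ shows that $\langle x'_j\rangle=\langle x_i\rangle$. So $D$ and $E$ have the same chains. If $d'=d$, then $C_S(T_D)=C$ and $D=E$, which is excluded. By symmetry we may thus assume that $d'=d+1$. Then $\langle v'_{j,1}\rangle=\langle z_i\rangle$ and $\wt D=\wt C+\langle x_i\mid i\in I_E\rangle$. So $w_E$ maps $\wt D$ onto the ideal $\wt C+\langle v_{i,1}\mid i\in I_E\rangle$ of $\wt S$, again a contradiction.
\end{proof}

\begin{Prop}\label{p:split}
We have $S=S_0\times\prod_E S_E$, where $E$ runs over the non-normal members of $\E$, and $S_0$ is the common centralizer of the corresponding groups $T_E$ and (when $D_E\in\E$) $T_{D_E}$. The weight spaces of each $\wt S_E$ are lines of non-zero weight. If $Z_E\ne0$, then $D_E\in\E$.
\end{Prop}

\begin{proof}
The subgroup $C_{Z(S)}(T)$ is $\Gamma$-invariant and lies in every member of $\E$. By Lemmas~\ref{l:inv}(1) and \ref{l:std}(1) it is normal in $\F$, so it is trivial. If $D_E\notin\E$, then $Z_E\le C_{Z(S)}(T)$ by Lemma~\ref{l:tri}. This proves the last statement.

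Let $T^E$ be $T_ET_{D_E}$ if $D_E\in\E$, and $T_E$ otherwise. By Lemma~\ref{l:tri}, $\wt S_E$ is the sum of the weight spaces on which $T^E$ acts non-trivially, and these are lines. Hence $S=S_E\times C_S(T^E)$. Let $E'\in\E$ be another non-normal member. Then $T_{E'}$ centralizes $S_E$ by Lemma~\ref{l:tri}. So $S_E\le D_{E'}$, and $D_{E'}\ne D_E$. Applying the lemma again, we find that $T^{E'}$ centralizes $S_E$. The result follows.
\end{proof}

\subsection{The root system}
Let $\E_0$ consist of the normal members of $\E$ which are not of the form $D_E$. Put $I_0=\bigcup_{D\in\E_0}I_D$. By Lemma~\ref{l:tri}, each $D\in\E_0$ contains every $S_E$. The weights of $\wt S_0$ are exactly the weights of $\wt S$ supported on $I_0$, and they include the $\alpha_i$ for $i\in I_0$.

\begin{Prop}\label{p:roots}
The $\alpha_i$, $i\in I_0$, form a base of a finite root system $\Sigma$ with Cartan integers $\alpha_j(h_i)$. The weights of $\wt S_0$ are the positive roots, and each weight space is a line. Furthermore, $\wt S_0$ is the nilradical $\mathfrak n$ of a Borel subalgebra of type $\Sigma$ over $k$, with Chevalley generators $e_i$.
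\end{Prop}

\begin{proof}
We first show that $\alpha_j(h_i)\le0$ for distinct $i,j\in I_0$. Let $i\in I_D$ and $j\in I_{D'}$. The claim is clear if $D=D'$, so assume $D\ne D'$. The $\FF_pT$-modules $S/(D+\Phi(S))$ and $S/(D'+\Phi(S))$ are irreducible. If $D$ maps onto the second, then $\alpha_j$ is a weight of $D/([S,D]+pD)$, and Lemma~\ref{l:low} gives the claim.

Otherwise $D+\Phi(S)=D'+\Phi(S)$, so $D$ and $D'$ have the same set of simple roots. Interchanging them if necessary, we may assume that $D\not\le D'$. Every weight of $S/D'$ is a non-empty sum of simple roots of $D$, so its coordinates in $I_D$ have positive sum. This contradicts Lemma~\ref{l:low}.

Let $m(\lambda)$ be the length of $(\wt S_0)_\lambda$, and regard the weights of $\wt S_0$ as a multiset with multiplicities $m$. For $i\in I_D\subseteq I_0$ define $s_i(\lambda)=\lambda-\lambda(h_i)\alpha_i$. By Lemma~\ref{l:lef}(1), $s_i$ preserves the multiset of weights of $D\cap S_0$. It also permutes the weights of $S/D$ other than $\alpha_i$. Hence
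\begin{equation}\label{e:refl}
\text{the weights of $\wt S_0$, with one copy of $\alpha_i$ removed, form an $s_i$-invariant multiset.}
\end{equation}
Let $\mathcal X$ be the real span of these weights. The form $\sum m(\lambda)\lambda^2$ on the dual of $\mathcal X$ is positive definite, and by \eqref{e:refl} it is invariant under each $s_i$. So, for the dual inner product on $\mathcal X$, we have $\lambda(h_i)=2(\lambda,\alpha_i)/(\alpha_i,\alpha_i)$. By \eqref{e:refl} again, $\rho=\sum m(\lambda)\lambda$ satisfies $\rho(h_i)=2$ for all $i\in I_0$. Thus the $\alpha_i$ lie in an open half-space and have pairwise non-positive inner products. They are therefore linearly independent, and $(\alpha_j(h_i))$ is a Cartan matrix of finite type. This defines $\Sigma$.

Let $\Pi$ be the set of non-empty sums of the $\alpha_i$, $i\in I_0$, with repetitions allowed. Let $\Lambda$ be the set of vectors in $\ZZ^I\setminus\Pi$ that are supported on $I_0$. Then $\Lambda$ is invariant under $\Fr$ and $\Gamma$, and $\Lambda-\alpha_i\subseteq\Lambda$ for $i\in I_0$. Define $Y\le S_0$ by $\wt Y=\bigoplus_{\lambda\in\Lambda}\wt S_\lambda$, and let $J\le S_0$ be the ideal of $S$ generated by $Y$.

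For $D\in\E_0$ the weights of $S/D$ lie in $\Pi$. So $J\le D$, and $J$ is $A_D$-invariant by Lemma~\ref{l:inv}(2). For $D\in\E\setminus\E_0$ we have $J\le S_0\le C_D(T_D)$, and $J$ is $A_D$-invariant by Lemma~\ref{l:inv}(1). Hence $J\le O_p(\F)$ is trivial, and all weights of $\wt S_0$ lie in $\Pi$.

Let $m_0$ be the characteristic function of $\Sigma^+$. The multiset $\Sigma^+$ also satisfies \eqref{e:refl}, so $m-m_0$ is invariant under the Weyl group. It is supported on $\Pi$, and the longest element of the Weyl group maps $\Pi$ to $-\Pi$. Hence $m=m_0$.

Let $\beta\in\Sigma^+$ be non-simple. Then $\beta(h_i)>0$ for some $i\in I_0$, say $i\in I_D$. If $\wt S_\beta\subseteq\wt D$, then $\wt S_\beta\subseteq[e_i,\wt D]$ by Lemma~\ref{l:lef}(1). Otherwise $\beta$ is the weight of a commutator in $\wt{S/D}$. So the $e_i$ generate $\wt S_0$.

The Coxeter number $h$ of each component of $\Sigma$ satisfies $h-1\le n<p$. Kostant's formula for $H_*(\mathfrak n,k)$ holds when $p\ge h-1$ \cite[Section 2]{PT}. In degree $2$ it says that $\mathfrak n$ has defining relations of weights $\alpha_j+(1-\alpha_j(h_i))\alpha_i$ with $i\ne j$. None of these is a root, so the relations hold in $\wt S_0$. We obtain a surjection $\mathfrak n\to\wt S_0$, which is an isomorphism by dimension.
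\end{proof}

In particular, $S$ has exponent $p$, and all weight spaces of $\wt S$ are lines of non-zero weight. Thus $S=[S,T]$, and so $O^p(\F)=\F$.

\subsection{Identification}
The permutation $\Fr$ of $I_0$ preserves the Cartan matrix, and its orbits are the sets $I_D$ with $D\in\E_0$.

\begin{Def}
The \emph{type} of $\F$ consists of the Dynkin diagram of $\Sigma$ with the permutation $\Fr$, together with one triple for each non-normal $E\in\E$. The triple consists of $\ell$, $q$ and a label. The label is $(R)$ if $D_E\notin\E$, it is $(V,R)$ if $D_E\in\E$ and $Z_E=0$, and it is $(V,Q)$ if $Z_E\ne0$.
\end{Def}

The complements $\Gamma$ are all conjugate, so the type is an isomorphism invariant of $\F$. Since $d\ge3$, we have $\ell\ge2$, and $\ell\ge3$ for the label $(V,Q)$.

\begin{Prop}\label{p:unique}
Suppose that $\F$ on $S$ and $\F'$ on $S'$ have the same type. Then there is an isomorphism $S\to S'$ which carries weight spaces to weight spaces, $\E$ to $\E'$, and each $A_E$ to the corresponding group $A_{E'}$.
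\end{Prop}

\begin{proof}
The Lie algebra $\wt S$ is generated by the $e_i$ for $i\in I_0$, together with the $x_i$ and $v_{i,d}$ of the factors $S_E$. The lines of these generators are permuted by $\Fr$. By Hilbert's Theorem 90, we may scale the generators so that $\Fr$ permutes them. Do the same for $S'$. By Propositions~\ref{p:split} and \ref{p:roots}, matching the generators gives an isomorphism $\wt S\to\wt{S'}$ commuting with $\Fr$, and hence an isomorphism $S\to S'$. The type determines the weight of each generator, by Lemma~\ref{l:tri} and Proposition~\ref{p:roots}. It also determines each member of $\E$ as a sum of weight spaces. So it remains to show that $A_E$ is determined by $E$ and the graded Lie algebra $\wt S$.

Let $P=w_E\Aut_S(E)w_E^{-1}$, so that $A_E=\langle\Aut_S(E),P\rangle$. The groups $P$ and $\Aut_S(E)$ are the only Sylow $p$-subgroups of $A_E$ normalized by $T_E$, so $P$ is $T$-invariant. Then $(\log P)\otimes k$ is a $T$-invariant Lie algebra of derivations of $\wt E$. It contains $\ad\wt E$, with quotient $\uu^-$. By Lemma~\ref{l:lef}(3), each $f_i$ lifts to a derivation $\hat f_i$ of degree $-\alpha_i$ in this algebra.

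The map $[\ad e_i,\hat f_i]$ preserves each line $\wt E_\lambda$ and acts as $h_i$ on every $H_E$-section. So it acts on $\wt E_\lambda$ as $\lambda(h_i)$. By Lemma~\ref{l:lef}(2), this property determines $\hat f_i$. Since $(\log P)\otimes k$ is generated by $\ad\wt E$ and the $\hat f_i$, the group $P$ is determined, and therefore so is $A_E$.
\end{proof}

Put $\F_*=\langle\Inn(S),A_E\mid E\in\E\rangle$. Let $\widehat\Gamma$ be the group of automorphisms of $S$ which permute the weight spaces, the members of $\E$, and correspondingly the groups $A_E$. There are $n<p$ weight spaces, all of them lines, so $\widehat\Gamma$ is a $p'$-group. It contains $\Gamma$ and normalizes $\F_*$. Let $K$ be generated by those $\gamma\in\Inn(S)\widehat\Gamma$ whose restriction to some $\F_*$-centric subgroup lies in $\F_*$. By Proposition~\ref{p:unique}, the data $\F_*$, $\widehat\Gamma$ and $K$ depend only on the type.

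\begin{Lem}\label{l:opp}
We have $\Aut^0_\F(S)=K$ and $O^{p'}(\F)=\langle\F_*,K\rangle$.
\end{Lem}

\begin{proof}
Set $\widehat\F=\langle\F_*,\widehat\Gamma\rangle$. Every morphism of $\widehat\F$ is a morphism of $\F_*$ followed by the restriction of an element of $\widehat\Gamma$. By Lemma~\ref{l:std}(1), the same holds for $\F$ and $\Gamma$. So $\F$ and $\F_*$ have the same centric subgroups. Also, for $P\le S$, the quotient $\Aut_{\widehat\F}(P)/\Aut_{\F_*}(P)$ is a section of $\widehat\Gamma$. Hence every $p$-element of $\Aut_{\widehat\F}(P)$ lies in $\F_*$. In particular $O^{p'}_*(\F)=\F_*$.

By Lemma~\ref{l:std}(3), it now suffices to prove the following: if $\gamma\in\Inn(S)\widehat\Gamma$ and $\gamma|_P\in\F_*$ for a centric subgroup $P$, then $\gamma\in\Aut_\F(S)$. We use downward induction on $|P|$, the case $P=S$ being trivial.

Put $N=N_S(P)$. By saturation, $\gamma|_P$ extends to an $\F$-isomorphism $\psi:N\to\gamma(N)$. The automorphism $\gamma^{-1}\psi$ of $N$ is trivial on the centric subgroup $P$. So it is a $p$-element and lies in $\F_*$. Hence $\gamma|_N\in\F$, and there is $\delta\in\Gamma$ with $\delta^{-1}\gamma|_N\in\F_*$. By induction $\delta^{-1}\gamma\in\Aut_\F(S)$, as required.
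\end{proof}

\begin{proof}[Proof of the Main Result]
The last sentence of the statement was proved after Proposition~\ref{p:roots}. By Proposition~\ref{p:unique} and Lemma~\ref{l:opp}, the type of $\F$ determines $O^{p'}(\F)$ up to isomorphism. We now find the types of the systems in the statement.

Let $G$ be a simple group of Lie type ${}^aX(p^r)$ of rank at least $2$. Its $p$-fusion system has trivial $O_p$, and its essential subgroups are the unipotent radicals of the minimal parabolic subgroups properly containing a Borel subgroup. The groups $T_D$ are the tori of the rank one Levi subgroups. They generate the Cartan subgroup, so this fusion system equals its own $O^{p'}$. Its type consists of $r$ copies of the diagram $X$, permuted cyclically by $\Fr$, with $\Fr^r$ inducing a symmetry of order $a$.

For a polynomial system as in (2), the subgroup $R$ or $Q$ is a non-normal essential subgroup. If $E\in\E$ is conjugate to it, then comparing orders in Definition~\ref{d:chain} gives $C=Z_E$. So $S_E=S_\ell(q)$ and $D_E=V$. The type is therefore the single triple named in the notation for the system. By Lemma~\ref{l:std}(3) and (4), a product of systems from (1) and (2) equals its own $O^{p'}$, and its type is the union of the types of its factors.

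Now consider an $\Fr$-orbit of connected components of the diagram of $\F$. It corresponds to a direct factor of $S$. If its nodes formed a single $\Fr$-orbit $I_D$, then this factor would centralize $D$ and intersect it trivially. That is impossible, as $D$ is centric. So each orbit of components is the type of a simple group of rank at least $2$.

Hence $\F$ has the same type as a product $\G$ of systems from (1) and (2), and $O^{p'}(\F)\cong O^{p'}(\G)=\G$. The factors can be read from the type of $\G$, so they are unique. Finally, each such product is saturated and has trivial $O_p$, so it occurs.
\end{proof}

We can now list the systems $\F$ themselves. The proof of Proposition~\ref{p:unique} describes $\widehat\Gamma$: its elements rescale the generators of $\wt S$ and permute them, commuting with $\Fr$ and preserving the type. So it is made up of diagonal, field and graph automorphisms and permutations of isomorphic factors.

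\begin{Thm}\label{t:all}
Let $\G$ be a product as in the Main Result, and define $\widehat\Gamma$ and $K$ from $\G$. Up to isomorphism, the saturated fusion systems $\F$ with $O^{p'}(\F)\cong\G$ are exactly the systems $\langle\G,\Delta\rangle$ with $\widehat\Gamma\cap K\le\Delta\le\widehat\Gamma$. All of them have trivial $O_p$.
\end{Thm}

\begin{proof}
If $O^{p'}(\F)\cong\G$, then $O_p(\F)\le O_p(O^{p'}(\F))=1$. By the proof of the Main Result, $\F$ and $\G$ have the same type. After the identification in Proposition~\ref{p:unique}, Lemma~\ref{l:opp} gives $\F=\langle\G,\Gamma\rangle$ and $\widehat\Gamma\cap K\le\Gamma\le\widehat\Gamma$.

Conversely, let $\F=\langle\G,\Delta\rangle$. By Lemma~\ref{l:opp}, $\Delta$ normalizes $\G$. So every morphism of $\F$ has the form $\chi\delta$, with $\delta$ the restriction of an element of $\Delta$ and $\chi\in\G$. Let $P$ be fully $\G$-normalized. Then $\Aut_\F(P)/\Aut_\G(P)$ is a $p'$-group, so $P$ is fully $\F$-automized. For an isomorphism $\chi\delta$ onto $P$ we have $N_{\chi\delta}=\delta^{-1}(N_\chi)$, so $P$ is $\F$-receptive. Hence $\F$ is saturated. It contains $\G=O^{p'}(\G)$ with index prime to $p$, and so $O^{p'}(\F)=\G$.
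\end{proof}

\section{Saturated fusion systems on $p$-groups of small order}\label{s:small}

Recall that $\F$ is reduced if $O_p(\F)=1$ and $\F=O^p(\F)=O^{p'}(\F)$. In our range the reduced systems are exactly the products in the Main Result. A group ${}^aX(p^r)$ with $\nu$ positive roots contributes a factor of order $p^{r\nu}$. A polynomial system with $q=p^r$ contributes a factor of order $p^{r(\ell+2)}$. Counting gives the next result.

\begin{Thm}\label{t:small}
For $p>\max\{13n,n^3/6\}$, the number of reduced fusion systems on groups of order $p^n$ does not depend on $p$. For $3\le n\le8$, the systems with a single factor and the total numbers are given in the following table. Here $\Pol_\ell(q)$ stands for two systems if $\ell=2$ and for three systems if $\ell\ge3$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|l|l|c|}
\hline
$n$ & $p\ge$ & Lie type & polynomial & total, with products\\ \hline
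$3$ & $41$ & $\PSL_3(p)$ & $-$ & $1$\\
$4$ & $53$ & $\PSp_4(p)$ & $\Pol_2(p)$ & $3$\\
$5$ & $67$ & $-$ & $\Pol_3(p)$ & $3$\\
$6$ & $79$ & $\PSL_3(p^2)$, $\PSL_4(p)$, $\PSU_4(p)$, $\mathrm G_2(p)$ & $\Pol_4(p)$ & $8$\\
$7$ & $97$ & $-$ & $\Pol_5(p)$ & $6$\\
$8$ & $107$ & $\PSp_4(p^2)$ & $\Pol_6(p)$, $\Pol_2(p^2)$ & $15$\\ \hline
\end{tabular}
\end{center}
\end{Thm}

The rows with $n\le5$ were already known \cite{RV,MM,Gr3,PS}. The row $n=6$ has the following consequence.

\begin{Cor}\label{c:six}
Suppose that $p\ge79$, $|S|=p^6$ and $\F$ is a saturated fusion system on $S$ with $O_p(\F)=1$. Then one of the following holds.
\begin{enumerate}
\item $S$ is a Sylow $p$-subgroup of $G=\PSL_3(p)\times\PSL_3(p)$, $\PSL_3(p^2)$, $\PSL_4(p)$, $\PSU_4(p)$ or $\mathrm G_2(p)$, and $O^{p'}(\F)\cong\F_S(G)$.
\item $S\cong S_4(p)$, and $O^{p'}(\F)$ is $\Pol_4(p;R)$, $\Pol_4(p;V,R)$ or $\Pol_4(p;V,Q)$.
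\end{enumerate}
\end{Cor}

The group $S_4(p)$ is the Blackburn group $B(p,6;0,0,0,0)$. So Corollary~\ref{c:six} proves \cite[Conjecture 1]{PS} for $p\ge79$, including the isomorphism type suggested there. We read the final clause of that conjecture, on pruning, up to subsystems of index prime to $p$. Our method does not settle the conjecture for $7\le p\le73$.

\section{Concluding observations}

The Main Result needs a lower bound on $p$ that grows at least linearly with $n$. For $p\ge 11$, the systems of Parker and Stroth \cite{PSt} live on groups of order $p^{p-1}$ and are not of the form described in the Main Result. The further examples on the extraspecial group of order $13^3$ in \cite{RV} show that $p>4n$ is not enough.

The cubic bound was used only in \eqref{e:bound}, to turn a congruence into an equality. Every other step requires only $p>13n$. So the Main Result holds for $p>13n$ whenever all essential subgroups of $\F$ are normal in $S$. We do not know whether Proposition~\ref{p:trace} remains true under a linear bound.

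\end{document}
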